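\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Universality at the random matrix hard edge\\ for continuous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the smallest points of a beta ensemble on the half-line converge in total variation to the eigenvalues of the stochastic Bessel operator whenever the equilibrium density has an inverse square root singularity at the origin. This holds for all $\beta>0$, all $a>-1$ and any continuous confining potential, with no smoothness, convexity or one-cut assumption. Among densities of power type we give a necessary and sufficient condition for this limit. If one knows only that the equilibrium mass of $[0,x]$ behaves like $\sqrt x$, the result can fail, and a Dini condition on the potential at the single point $0$ is the exact threshold.
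\end{abstract}

\section{Introduction}

The smallest eigenvalues of a nearly square sample covariance matrix are pressed against the origin, and they fluctuate differently from the rest of the spectrum. This is the hard edge. Its natural general setting is the law of $n$ points $0<\lambda_1<\dots<\lambda_n$ with density
\begin{equation}\label{law}
\frac1Z\prod_{j<k}(\lambda_k-\lambda_j)^\beta\prod_{k=1}^n\lambda_k^{\frac\beta2(a+1)-1}e^{-\beta nV(\lambda_k)} .
\end{equation}
Here $\beta>0$, $a>-1$, and $V$ is a \emph{potential}, by which we mean any continuous function on $[0,\infty)$ with $V(x)/\log x\to\infty$ at infinity. The choice $V(x)=x/2$ gives the $(\beta,a)$-Laguerre ensemble, which for $\beta=1,2,4$ and integer $a$ is the spectrum of a Wishart matrix.

The Laguerre limit is known for all parameters. Let $b$ be a Brownian motion, and put $\mathfrak m(dx)=e^{-(a+1)x-2b(x)/\sqrt\beta}dx$ and $\mathfrak s(dx)=e^{ax+2b(x)/\sqrt\beta}dx$. The stochastic Bessel operator $\mathfrak G_{\beta,a}$ is defined through its inverse on $L^2(\RR_+,\mathfrak m)$,
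\[
(\mathfrak G_{\beta,a}^{-1}\psi)(x)=\int_0^\infty \mathfrak s([0,x\wedge y])\,\psi(y)\,\mathfrak m(dy).
\]
Starting from the matrix models of \cite{DE}, Ram\'irez and Rider proved the following conjecture of Edelman and Sutton \cite{ES}.

\medskip\noindent
{\bf Theorem} (\cite{RR}, Theorem 1). {\em Almost surely $\mathfrak G_{\beta,a}$ has discrete spectrum $0<\Lambda_1<\Lambda_2<\cdots$. If $V(x)=x/2$, then $n^2(\lambda_1,\dots,\lambda_k)\Rightarrow(\Lambda_1,\dots,\Lambda_k)$ for every $k$.}
\medskip

One expects the same limit for any $V$ that produces a hard edge. At $\beta=1,2,4$ orthogonal polynomials give many results of this kind \cite{Van,DGKV,Lub}. At $\beta=2$, for a weight that does not vary with $n$, Eichinger, Luki\'c and Woracek \cite{ELW} have a necessary and sufficient condition. For general $\beta$, the Jacobi ensemble is treated in \cite{HM}. The work closest to ours is that of Rider and Waters \cite{RW}, who prove universality when $\beta\ge1$ and $V$ is a polynomial with $x\mapsto V(x^2)$ uniformly convex. Kwak \cite{Kwak} covers the same potentials for all $\beta>0$ and $a>0$, with a rate for the inverse operators. A separate approach to universality uses loop equations \cite{BH,Loop}, which involve $V'$. The bibliography of \cite{Loop} lists hard edge counterparts that we have not been able to consult, and these may overlap with our results for smooth $V$.

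Our main result asks nothing of $V$ except that it produce a hard edge. Let $\mu$ be the equilibrium measure, the probability measure on $[0,\infty)$ that minimizes
\[
I(\mu)=\iint\log\frac1{|x-y|}\,\mu(dx)\mu(dy)+2\int V\,d\mu ,
\]
and write $M(x)=\mu([0,x])$.

\begin{theorem}\label{main}
Let $\beta>0$, $a>-1$, and let $V$ be any potential. Suppose that near the origin $\mu$ has a density with
\[
\rho(x)\sim\frac{c_V}{\pi\sqrt x}\quad\text{as }x\downarrow0,\qquad 0<c_V<\infty .
\]
Then for every $k$ the law of $c_V^2n^2(\lambda_1,\dots,\lambda_k)$ converges in total variation to that of $(\Lambda_1,\dots,\Lambda_k)$.
\end{theorem}

The support of $\mu$ may have any number of components, and $\mu$ may be arbitrarily irregular away from the origin. Theorem \ref{main} is a case of a characterization. Say that a positive function $\rho$ on $(0,\delta_0]$ is of \emph{power type} if, for some $C_0$ and some $\gamma\in(0,\frac12]$,
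\begin{equation}\label{power}
C_0^{-1}(y/x)^{1/2}\le \rho(x)/\rho(y)\le C_0\,(y/x)^{1-\gamma},\qquad 0<x\le y\le\delta_0 .
\end{equation}

\begin{theorem}\label{iff}
Let $\beta>0$ and $a>-1$, and suppose that near the origin $\mu$ has a density of power type. The following are equivalent.
\begin{enumerate}
\item[(i)] $M(rx)/M(x)\to\sqrt r$ as $x\downarrow0$, for every $r>0$.
\item[(ii)] There are $s_n>0$ such that $\lambda_k/s_n\Rightarrow\Lambda_k$ for every $k$.
\item[(iii)] If $nM(\ell_n)\to2/\pi$, then $\ell_n^{-1}(\lambda_1,\dots,\lambda_k)\to(\Lambda_1,\dots,\Lambda_k)$ in total variation for every $k$.
\end{enumerate}
\end{theorem}

\noindent{\em Remark.} For $V(x)=x^p$, the density is asymptotic to a multiple of $x^{-1/2}$, $x^{-1/2}\log(1/x)$ or $x^{p-1}$ according as $p>\frac12$, $p=\frac12$ or $p<\frac12$ (see \cite[Section IV.5]{ST}). So at every $\beta$ the Bessel limit holds exactly when $p\ge\frac12$. At $p=\frac12$ the scale $\ell_n$ is of order $(n\log n)^{-2}$.

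\subsection*{Rough potentials and the threshold}

It is natural to hope that the density can be dispensed with, and that $M(x)\sim\frac2\pi c_V\sqrt x$ is enough in Theorem \ref{main}. This is false. The next theorem says exactly how much control of $V$ at the origin restores it.

\begin{theorem}\label{dini}
Let $\beta>0$ and $a>-1$. Let $\omega$ be continuous and nondecreasing on $[0,1]$ with $\omega(0)=0$, and consider the potentials with $|V(x)-V(0)|\le\omega(x)$ on $[0,1]$.
\begin{enumerate}
\item[(a)] Suppose $\int_0^1\omega(x)x^{-3/2}dx<\infty$. Then for every such $V$ the limit
\[
c_V=\lim_{x\downarrow0}\frac{\pi M(x)}{2\sqrt x}
\]
exists and is finite. If $c_V>0$, the conclusion of Theorem \ref{main} holds. If $V$ is minimal at $0$, then $c_V>0$.
\item[(b)] Suppose the integral diverges. Then there is such a $V$, minimal at $0$, for which $c_V$ exists and lies in $(0,\infty)$, but $n^2\lambda_1\to0$ in probability along a subsequence.
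\end{enumerate}
\end{theorem}

Thus every potential with $0\le V(x)-V(0)$ on $[0,\infty)$ and $V(x)-V(0)=O(x^{1/2+\eps})$ at the origin has the Bessel limit. This includes the potentials of \cite{RW,Kwak}. In contrast to those papers, we say nothing about eigenvectors or rates. We also leave open whether the examples in (b) have a Bessel limit on some other scale.

The proofs use no matrix model beyond the theorem of \cite{RR}. We first show that $nM(\lambda_j)/j$ is close to one as soon as $j$ exceeds a large constant. This comes from moving one particle at a time and applying the maximum principle to the characteristic polynomial. The idea of estimating Lagrange polynomials of a Coulomb gas in this way is due to Ameur \cite{Am,AR}; see also Thoma's maximum principle \cite{Th}. We then condition on the particles of large index. The conditional law of the others is monotone and scale covariant, so a small relative error in the boundary data causes only a small relative error in the limit. Such monotonicity is a known consequence of the FKG inequality, used for beta ensembles by Liu and Zhang \cite{LZ}. Related conditional descriptions of the limit processes appear in \cite{MS} for the hard edge at $\beta=2$, and in \cite{DHLM,As} for the bulk.

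Theorem \ref{main} is proved in Section 2, the proof of Theorem \ref{iff} is completed in Section 3, and Theorem \ref{dini} is proved in Section 4.

\section{Convergence of the spectrum}

From now on $\alpha=\frac\beta2(a+1)>0$, and we subtract a constant so that $V(0)=0$. The letters $c,C$ denote positive constants independent of $n$. For a measure $\sigma$ on $(0,\infty)$ write
\[
\UU\sigma(z)=\int\log|1-z/y|\,\sigma(dy).
\]
If $\sigma(dy)=dy/(2\sqrt y)$, then $\UU\sigma(z)=\pi\operatorname{Re}\sqrt{-z}$, which vanishes on $[0,\infty)$.

We use two classical facts. First, $\mu$ has compact support $S$ and no atoms, the function $\int\log|z-y|\,\mu(dy)$ is continuous on $\CC$, and $V(x)-\int\log|x-y|\,\mu(dy)$ attains its minimum over $[0,\infty)$ at every point of $S$ \cite[Sections I.1, I.4, I.5]{ST}. When $0\in S$, the function $U=\UU\mu$ therefore satisfies
\begin{equation}\label{EL}
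U\le V\ \text{ on }[0,\infty),\qquad U=V\ \text{ on }S .
\end{equation}
Second, $n^{-1}\sum\delta_{\lambda_j}\to\mu$ weakly in probability. The usual large deviation proof \cite[Section 2.6]{AGZ} is unaffected by the factor $\lambda^{\alpha-1}$. Its upper bound needs only $\int x^{\alpha-1}e^{-\beta V(x)}dx<\infty$, and the lower bound on $Z$ can be obtained from bounded densities with compact support in $(0,\infty)$.

\subsection*{Outline}

All errors will be measured with one function,
\[
g(z)=\int_0^1\log|1-z/y|\,\frac{dy}{2\sqrt y}.
\]
It is continuous, harmonic off $[0,1]$, and satisfies
\begin{equation}\label{g}
\log(1+|z|)\le g(z)\le\min\bigl\{\pi\sqrt{|z|},\ 2+\log(1+|z|)\bigr\}.
\end{equation}
Indeed $g(|z|)\le g(z)\le g(-|z|)$, from which the upper bounds follow. For $0\le x\le1$ we have $g(x)=-\int_1^\infty\log(1-x/y)\,dy/(2\sqrt y)\ge x$, and $g(x)-\log x$ increases on $[1,\infty)$. This gives the lower bound.

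The following notion lets us treat the three theorems together. A measure $\nu$ on $(0,\infty)$ is a \emph{profile} of $V$ if it has these two properties.
\begin{enumerate}
\item[(P1)] $\int(1+y)^{-1}\nu(dy)<\infty$, and on some $(0,\delta_0]$ the measure $\nu$ has a density $\rho$ of power type. Moreover $\nu((0,x])\sim M(x)$ as $x\downarrow0$, and $u=\UU\nu$ is continuous.
\item[(P2)] For every $\eps>0$ there are $\delta\in(0,\delta_0/4]$ and $\eps_i\ge0$ with $\sum_{i\ge0}\eps_i\le\eps$ such that the function
\[
\Omega(z)=\sum_{i\ge0}\eps_i\sqrt{r_i}\,g(z/r_i),\qquad r_i=2^{-i}\delta,
\]
satisfies $|V-u|\le\Omega$ on $[0,2\delta]$ and $|U-u|<\Omega$ on $\{\delta/2\le|z|\le2\delta\}$.
\end{enumerate}
If $\mu$ has a density of power type, it is itself a profile: $V=U=u$ on $[0,\delta_0]$ by \eqref{EL}, and one takes $\Omega=\eps\sqrt\delta\,g(\cdot/\delta)$.

For any profile, \eqref{power} gives, for $0<x\le y\le\delta_0$,
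\begin{equation}\label{potter}
M(x)\asymp x\rho(x),\qquad \rho(x)\ge\frac c{\sqrt x},\qquad c\Bigl(\frac yx\Bigr)^{\gamma}\le\frac{M(y)}{M(x)}\le C\Bigl(\frac yx\Bigr)^{1/2}.
\end{equation}
The last upper bound persists for $y>\delta_0$. The rescaled measures $\nu_r(B)=\nu(rB)/M(r)$, $r\le\delta_0$, satisfy
\begin{equation}\label{dom}
\frac{d\nu_r}{dy}\le C(y^{\gamma-1}+y^{-1/2})\ \text{ on }(0,\delta_0/r],\qquad \int_{\delta_0/r}^\infty\frac{\nu_r(dy)}y\le C\sqrt r .
\end{equation}
Hence every sequence $r\downarrow0$ has a subsequence along which $\nu_r$ converges vaguely to an absolutely continuous $\sigma$ with $\sigma([0,1])=1$, and
\begin{equation}\label{blow}
u(rz)/M(r)=\UU\nu_r(z)\to\UU\sigma(z)\qquad\text{for every }z\in\CC .
\end{equation}

The main estimate is the following rigidity statement.

\begin{lemma}\label{rigid}
If $V$ has a profile, then for every $\eps>0$ there are $K$ and $\eta>0$ such that
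\[
\liminf_{n\to\infty}\PP\bigl(|nM(\lambda_j)-j|\le\eps j\ \text{ for all }K\le j\le\eta n\bigr)\ge1-\eps .
\]
\end{lemma}

Next we describe the possible limits. Let $\mathcal X$ be the space of nondecreasing sequences $x=(x_j)_{j\ge1}$ in $[0,\infty]$ with $\sum(1+x_j)^{-1}<\infty$. We give it the $\ell^1$ distance between the sequences $((1+x_j)^{-1})_j$, and pad finite configurations with $\infty$. When $0<x_{K+1}<\infty$, let $\pi_K(\cdot\,|\,x)$ be the law on $0<y_1<\dots<y_K<x_{K+1}$ with density proportional to
\[
\prod_{i<j\le K}(y_j-y_i)^\beta\ \prod_{i\le K}\Bigl(y_i^{\alpha-1}\prod_{j>K}(1-y_i/x_j)^\beta\Bigr).
\]
By dominated convergence, this law is continuous in total variation at such $x$. Call a random $X\in\mathcal X$ \emph{Gibbsian} if all $X_j$ lie in $(0,\infty)$ and, for every $K$, the law of $(X_1,\dots,X_K)$ given $(X_j)_{j>K}$ is $\pi_K(\cdot\,|\,X)$.

\begin{lemma}\label{unique}
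There is at most one Gibbsian law under which $X_j\sim(\pi j/2)^2$ almost surely.
\end{lemma}

Granted these lemmas, we can prove the convergence.

\begin{proposition}\label{conv}
Suppose that $V$ has a profile, that $M$ satisfies Theorem \ref{iff}(i), and that $V(x)=o(M(x))$ as $x\downarrow0$. Then the conclusion of Theorem \ref{iff}(iii) holds.
\end{proposition}

\begin{proof}
Let $X^n=(\lambda_j/\ell_n)_j$. On the event in Lemma \ref{rigid}, with $\eps\le\frac12$ and $K\ge2$, \eqref{potter} gives $X^n_j\ge cj^2$ for $K\le j\le\eta n$. So for $K'\ge K$ and large $n$,
\[
\sum_{j>K'}(1+X_j^n)^{-1}\le C/K'+C/(\eta^2n),
\]
and $(X^n)$ is tight in $\mathcal X$. Let $X$ be a subsequential limit. Since $nM(\ell_nx)\to\frac2\pi\sqrt x$ locally uniformly, Lemma \ref{rigid} shows that, with probability at least $1-\eps$, we have $|\frac2\pi\sqrt{X_j}-j|\le2\eps j$ for all $j\ge K$. Hence $X_j\sim(\pi j/2)^2$ almost surely.

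Given $(X^n_j)_{j>K}$, the first $K$ points have the law $\pi^n_K(\cdot\,|\,X^n)$ obtained by reweighting $\pi_K(\cdot\,|\,X^n)$ by $\prod_i e^{-\beta nV(\ell_ny_i)}$. This weight tends to one locally uniformly, because $V=o(M)$. Realize the subsequential convergence almost surely. Then
\begin{equation}\label{tv}
\pi^n_K(\cdot\,|\,X^n)\to\pi_K(\cdot\,|\,X)\quad\text{in total variation on }\{X_{K+1}>0\}.
\end{equation}
Test against bounded continuous functions of $(x_j)_{j>K}$ that vanish when $x_{K+1}=0$. It follows that on $\{X_{K+1}>0\}$ the conditional law of the first $K$ coordinates of $X$ is $\pi_K(\cdot\,|\,X)$. In particular $X_1>0$ on this event. These events exhaust the probability space as $K\to\infty$, so $X$ is Gibbsian.

By Lemma \ref{unique} the law of $X$ depends neither on the subsequence nor on $V$. The potential $V(x)=x/2$ has $\rho(x)=\frac1{2\pi}\sqrt{(4-x)/x}$ and meets our hypotheses with $\ell_n=n^{-2}$. The theorem of \cite{RR} therefore identifies $X$ with $(\Lambda_j)$. Averaging \eqref{tv} with $K=k$ gives convergence in total variation.
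\end{proof}

Note that the proof also shows
\begin{equation}\label{weyl}
\Lambda_j\sim(\pi j/2)^2\quad\text{almost surely}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, and of (i)$\Rightarrow$(iii) in Theorem \ref{iff}]
Take $\nu=\mu$. Under (i), $\nu_r$ converges to $dy/(2\sqrt y)$. By \eqref{EL} and \eqref{blow} at $z=1$, we get $V(r)/M(r)=u(r)/M(r)\to0$, so Proposition \ref{conv} applies. The density in Theorem \ref{main} is of power type with $\gamma=\frac12$, it satisfies (i), and we may take $\ell_n=(c_Vn)^{-2}$.
\end{proof}

\subsection*{Estimates}

We begin with uniqueness. The FKG inequality \cite{KR} states that if a probability density $f$ on $\RR^K$ satisfies $f(y\vee z)f(y\wedge z)\ge f(y)f(z)$, then bounded nondecreasing functions have nonnegative covariance under $f$.

\begin{proof}[Proof of Lemma \ref{unique}]
The density of $\pi_K(\cdot\,|\,x)$ satisfies the FKG condition, because the ordered configurations form a sublattice and $\partial_i\partial_j\log(y_j-y_i)>0$. If $x_j\le x_j'$ for all $j>K$, the density of $\pi_K(\cdot\,|\,x)$ with respect to $\pi_K(\cdot\,|\,x')$ is a multiple of
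\[
\prod_{i\le K}\prod_{j>K}\Bigl(\frac{(1-y_i/x_j)_+}{1-y_i/x_j'}\Bigr)^\beta ,
\]
which is nonincreasing in each $y_i$. Hence $\pi_K(h\,|\,x)\le\pi_K(h\,|\,x')$ for bounded nondecreasing $h$.

Let $X$ and $X'$ be independent Gibbsian sequences with the stated growth, and let $\theta>1$. By scaling, $\theta X'$ is Gibbsian too. For a bounded, continuous, nondecreasing $h$ depending on $k\le K$ coordinates,
\[
\EE h(X)=\EE\,\pi_K(h\,|\,X)\le\EE h(\theta X')+2\|h\|_\infty\,\PP(X_j>\theta X_j'\text{ for some }j>K).
\]
Let $K\to\infty$ and then $\theta\downarrow1$. This gives $\EE h(X)\le\EE h(X')$, and equality follows by symmetry. Such functions $h$ determine the law.
\end{proof}

We turn to rigidity. Fix a profile $\nu$ and a sequence $\ell_n$ with $nM(\ell_n)\to2/\pi$. By \eqref{potter}, $cn^{-1/\gamma}\le\ell_n\le Cn^{-2}$. Put
\[
x_j=\lambda_j/\ell_n,\qquad N(y)=\#\{j:x_j\le y\},\qquad V_n(x)=nV(\ell_nx),\qquad w(x)=x^{\alpha-1}e^{-\beta V_n(x)},
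\]
and define $u_n$ and $\Omega_n$ in the same way as $V_n$. Apart from the law of large numbers, the only probabilistic input is the next lemma.

\begin{lemma}\label{exchange}
Let $P$ be a nonzero multiple of $\prod_j(z-x_j)$, and let $\varphi(x)=\alpha x^{\alpha-1}(1+x)^{-\alpha-1}$. Then
\[
\xi=\sum_{j=1}^n\frac{\varphi(x_j)}{|P'(x_j)|^\beta w(x_j)}\int_0^\infty\frac{|P(y)|^\beta w(y)}{|y-x_j|^\beta(1+N(y))^2}\,dy
\qquad\text{satisfies}\qquad\EE\xi\le2 .
\]
\end{lemma}

\begin{proof}
Label the points in uniformly random order, and let $f$ be their joint density. If $x^{j,y}$ is $x$ with $x_j$ replaced by $y$, then
\[
\frac{f(x^{j,y})}{f(x)}=\frac{|P(y)|^\beta w(y)}{|y-x_j|^\beta|P'(x_j)|^\beta w(x_j)} .
\]
Also $1+N(y)$ is at least the rank of $y$ in $x^{j,y}$. After this replacement, the variable $x_j$ appears in the expectation of the $j$th term only through $\varphi(x_j)$, which integrates to one. Thus $\EE\xi\le\sum_j\EE[\operatorname{rank}(x_j)^{-2}]=\sum_{r\le n}r^{-2}\le 2$.
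\end{proof}

Now set $\Phi_n(t)=\sum_j\log\frac{t+x_j}{1+x_j}$. Since $u(-t)\ge\nu((0,t])\log2$, \eqref{potter} gives
\begin{equation}\label{ulow}
u(-t)\ge c\sqrt t\quad(0<t\le\delta_0),\qquad u_n(-t)\ge ct^\gamma\quad(1\le t\le\delta_0/\ell_n).
\end{equation}

\begin{lemma}\label{potential}
For every $\eps>0$ there are $\delta>0$ and a tight sequence of random variables $\kappa_n$ such that, with probability tending to one,
\[
|\Phi_n(t)-u_n(-t)|\le\eps\,u_n(-t)+\kappa_n\qquad\text{for all }1\le t\le\delta/(4\ell_n).
\]
\end{lemma}

\begin{proof}
Take $\delta$ and $\Omega$ from (P2), and put $R=\delta/\ell_n$. Constants may depend on $\eps$. We have $\Omega=\UU(\varpi\,dy)$ with $0\le\varpi(y)\le\eps/(2\sqrt y)$ supported in $(0,\delta]$. By \eqref{potter} we may assume $\eps$ so small that $6\varpi\le\rho$.

The functions $u_n$, $\Omega_n$ and $g$ are all of the form $\UU\sigma$ with $\sigma$ obeying the bounds \eqref{dom} for $r=\ell_n$. It follows that
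\begin{equation}\label{osc}
u_n,\ \Omega_n\text{ and }g\text{ oscillate by at most $C$ on any unit disc in }\{|z|\le2R\}.
\end{equation}
Indeed, for $z,z'$ in such a disc, $\log|z-y|-\log|z'-y|$ is uniformly bounded in $L^p(dy)$ for each $1<p<\infty$, and is at most $C/y$ in modulus for $y>\delta_0/\ell_n$. The dominating density in \eqref{dom} lies in $L^q+L^3$ for some $q>1$, so H\"older's inequality applies.

\medskip\noindent{\em Step 1: the macroscopic scale.} Let
\[
H_n(z)=U(-1)+\frac1n\sum_j\log\frac{|z-\lambda_j|}{1+\lambda_j}.
\]
There are numbers $e_n\to0$ such that, with probability tending to one:
\begin{enumerate}
\item[(A)] $H_n\le U+e_n$ on $\{|z|\le2\delta\}$;
\item[(B)] $H_n\ge U-e_n$ on some circle $\{|z|=\delta'\}$ with $\delta/2\le\delta'\le\delta$;
\item[(C)] $\max_{|z|\le2\delta}(H_n-u-\Omega)\ge-e_n$.
\end{enumerate}
It is enough to check this along deterministic configurations whose empirical measures tend to $\mu$. For these, $H_n\to U$ locally uniformly off $[0,\infty)$. This gives (C), since $U$, $u$ and $\Omega$ are continuous and vanish at $0$.

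For (A), replace $|z-y|$ by $\max(|z-y|,\tau)$, pass to the limit in $n$, and let $\tau\downarrow0$ using Dini's theorem. For (B), the function $y\mapsto\int_{\delta/2}^\delta\log\frac{|x-y|}{1+y}dx$ is bounded and continuous, so $\int_{\delta/2}^\delta(H_n-U)\,dx\to0$. Hence $H_n(\delta')\ge U(\delta')-o(1)$ for some $\delta'\in[\delta/2,\delta]$. On the circle $|z|=\delta'$ we have $H_n(z)\ge H_n(\delta')$. With the continuity of $U$ this handles the points near $\delta'$, and locally uniform convergence handles the others.

From now on we assume (A)--(C) and take $n$ large.

\medskip\noindent{\em Step 2: the upper bound.} Put $A=1+3/\beta$ and $v^+=u_n+\Omega_n+Ag$. Normalize $P$ by $\log|P(z)|=nH_n(\ell_nz)-\Theta$, where the number $\Theta$ is chosen so that
\begin{equation}\label{upper}
\max_{|z|\le2R}\bigl(\log|P|-v^+\bigr)=0 .
\end{equation}
Since $g\le C\log n$ on this disc, (C) gives $\Theta\ge-o(n)$. Then (A) and (P2) give $\log|P|-v^+\le-cn$ for $R/2\le|z|\le2R$. As $\log|P|-v^+$ is harmonic off $[0,\infty)$, the maximum in \eqref{upper} is attained at some $x_*\in[0,R/2]$. At $\ell_nx_*$ we have $U\le V\le u+\Omega$, so (A) also gives $\Theta\le ne_n$.

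By \eqref{osc} and \eqref{upper}, $\log|P|\le\log|P(x_*)|+C(1+x_*)$ on the disc of radius $2(1+x_*)$ about $x_*$. Jensen's formula yields $N(x_*+1)\le C(1+x_*)$. Similarly $|P|\le C|P(x_*)|$ on the unit disc about $x_*$. By Cauchy's estimate, $|P|\ge\frac12|P(x_*)|$ on $[x_*,x_*+c_1]$ for a constant $c_1\in(0,1)$. For $y\in[x_*+c_1/2,\,x_*+c_1]$, the bound $V_n\le u_n+\Omega_n$ together with \eqref{osc} and \eqref{g} gives
\[
\log|P(y)|-V_n(y)\ge A\log(1+x_*)-C,\qquad y^{\alpha-1}\ge c(1+x_*)^{-1}.
\]
Therefore
\begin{equation}\label{J}
\int_0^\infty\frac{|P(y)|^\beta w(y)}{(1+y)^\beta(1+N(y))^2}\,dy\ge c(1+x_*)^{\beta A-\beta-3}=c .
\end{equation}

\medskip\noindent{\em Step 3: a lower bound near each particle.} Each term in the sum defining $\xi$ is at most $\xi$, and $|y-x_j|\le(1+y)(1+x_j)$. So \eqref{J} implies
\[
|P'(x_j)|^\beta e^{-\beta V_n(x_j)}\ge c\,\xi^{-1}(1+x_j)^{-\alpha-1-\beta}.
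\]
Put $\kappa=\beta^{-1}\log^+\xi$ and $A_1=1+(\alpha+1)/\beta$. For $x_j\le R+1$, write $D_j=|P'(x_j)|$ and $B_j=\max_{|z-x_j|\le1}|P(z)|$. Then
\[
\log D_j\ge(u_n-\Omega_n-A_1g)(x_j)-\kappa-C,\qquad \log B_j\le v^+(x_j)+C .
\]
The Taylor coefficients of $P$ at $x_j$ are at most $B_j$ in modulus. On the circle about $x_j$ of radius $\tau_j=D_j/(4B_j)\le\frac14$ we therefore have $|P|\ge D_j\tau_j-2B_j\tau_j^2=D_j^2/(8B_j)$. With $A_2=2A_1+A$ and \eqref{osc}, this gives
\begin{equation}\label{circle}
\log|P|\ge u_n-3\Omega_n-A_2g-2\kappa-C\qquad\text{on }\{|z-x_j|=\tau_j\}.
\end{equation}

\medskip\noindent{\em Step 4: the minimum principle.} For a large constant $L$, put
\[
v^-(z)=u_n(z)-3\Omega_n(z)-A_2\,g(z/L).
\]
We claim that $v^-$ is subharmonic. The measure generating $u_n$ has density $\rho_n(y)=n\ell_n\rho(\ell_ny)$ on $(0,\delta_0/\ell_n]$. The term $3\Omega_n$ removes at most half of this density. The last term removes $A_2/(2\sqrt{Ly})$ on $(0,L]$, where \eqref{power} and \eqref{potter} give
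\[
\rho_n(y)\ge c\rho_n(L)\sqrt{L/y}\ge cL^\gamma/\sqrt{Ly}
\]
with $c$ independent of $L$. The claim follows once $cL^\gamma\ge A_2$.

Let $\mathcal D$ be the disc $\{|z|<\delta'/\ell_n\}$ with the closed discs $\{|z-x_j|\le\tau_j\}$, $x_j\le R+1$, removed. Then $\log|P|-v^-$ is superharmonic in $\mathcal D$ and continuous on its closure. On the small circles it is at least $-2\kappa-C$, by \eqref{circle} and the bound $g(z)\le g(z/L)+2+\log L$ from \eqref{g}. On the outer circle $\Omega_n\ge cn$, so (B), (P2) and $\Theta\le ne_n$ give
\[
\log|P|\ge u_n-\Omega_n-2ne_n\ge v^- .
\]
Hence $\log|P|\ge v^--2\kappa-C$ throughout $\mathcal D$.

The segment $[-R/4,-1]$ lies in $\mathcal D$. Combining the last bound with \eqref{upper},
\[
\bigl|\log|P(-t)|-u_n(-t)\bigr|\le3\Omega_n(-t)+C\log(1+t)+2\kappa+C,\qquad1\le t\le R/4 .
\]
By \eqref{g} and \eqref{ulow}, $\Omega_n(-t)\le C_1\eps u_n(-t)$ with $C_1$ independent of $\eps$, and $C\log(1+t)\le\eps u_n(-t)+C'$. Finally, $\Phi_n(t)=\log|P(-t)|-\log|P(-1)|$, the number $u_n(-1)$ is bounded, and $\kappa$ is tight by Lemma \ref{exchange}. Renaming $\eps$ completes the proof.
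\end{proof}

To pass from logarithms to counts we use a standard continuity statement.

\begin{lemma}\label{tauber}
Let $\sigma_n$ and $\sigma$ be measures on $[0,\infty)$ that integrate $(1+y)^{-1}$, with $\sigma(\{1\})=0$. If $\int\log\frac{t+y}{1+y}\,\sigma_n(dy)\to\int\log\frac{t+y}{1+y}\,\sigma(dy)$ for every $t>0$, then $\sigma_n([0,1])\to\sigma([0,1])$.
\end{lemma}

\begin{proof}
These functions of $t$ are concave and differentiable, so their derivatives $\int(t+y)^{-1}\sigma_n(dy)$ converge too. The functions $(1+y)/(t+y)$, $t>0$, span a dense subspace of $C[0,\infty]$. Hence $(1+y)^{-1}\sigma_n\to(1+y)^{-1}\sigma$ weakly on $[0,\infty]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rigid}]
If the lemma fails for some $\eps$, the probability stays below $1-\eps$ along a sequence of $n$, for some $K_n\to\infty$ and $\eta_n\to0$ with $K_n\le\eta_nn$. Choose $p_n<q_n$ with $nM(p_n)=K_n/2$ and $M(q_n)=2\eta_n$. Then $p_n/\ell_n\to\infty$ and $q_n\to0$. It suffices to prove that
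\begin{equation}\label{count}
\sup_{p_n\le r\le q_n}\Bigl|\frac{\#\{j:\lambda_j\le r\}}{nM(r)}-1\Bigr|\to0\quad\text{in probability}.
\end{equation}
Indeed, with high probability $\lambda_j\in[p_n,q_n]$ for all $K_n\le j\le\eta_nn$, and taking $r=\lambda_j$ gives a contradiction.

By Lemma \ref{potential} and \eqref{ulow},
\[
\Delta_n=\sup\Bigl\{\Bigl|\frac{\Phi_n(t/\ell_n)}{nu(-t)}-1\Bigr|:\sqrt{p_n\ell_n}\le t\le\sqrt{q_n}\Bigr\}\to0\quad\text{in probability}.
\]
Take any deterministic configurations with $\Delta_n\to0$, and any $r_n\in[p_n,q_n]$. Pass to a subsequence along which $\nu_{r_n}\to\sigma$ as in \eqref{blow}, and put $\sigma_n=(nM(r_n))^{-1}\sum_j\delta_{\lambda_j/r_n}$. For each $t>0$,
\[
\int\log\frac{t+y}{1+y}\,\sigma_n(dy)=\frac{\Phi_n(tr_n/\ell_n)-\Phi_n(r_n/\ell_n)}{nM(r_n)}\to\UU\sigma(-t)-\UU\sigma(-1).
\]
Lemma \ref{tauber} gives $\sigma_n([0,1])\to\sigma([0,1])=1$, which proves \eqref{count}.
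\end{proof}

\section{Regular variation and the converse}

Lemma \ref{rigid} holds for every density of power type, whether or not it satisfies (i). So the limit law determines the shape of $M$.

\begin{proof}[Proof of Theorem \ref{iff}]
We have shown (i)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) is clear. Assume (ii), and let $Q$ be the inverse of $M$ near the origin. Since $x\rho(x)\asymp M(x)$, the function $\log Q(s)$ is Lipschitz in $\log s$.

Fix an integer $m\ge2$ and a small $\eps>0$. By \eqref{weyl} and (ii), for any sufficiently large fixed $k$ and all large $n$,
\[
|\log(\lambda_{mk}/\lambda_k)-2\log m|\le\eps
\]
with probability at least $\frac34$. By Lemma \ref{rigid}, if $k$ is large enough, then $|\log(\lambda_j/Q(j/n))|\le C\eps$ for $j=k$ and $j=mk$ with probability at least $\frac34$. The two events intersect, so
\[
\Bigl|\log\frac{Q(mk/n)}{Q(k/n)}-2\log m\Bigr|\le C\eps\quad\text{for all large }n .
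\]
Consecutive points $k/n$ have ratio tending to one, and $\eps$ is arbitrary. Hence $Q(ms)/Q(s)\to m^2$ as $s\downarrow0$. This extends to rational $m>0$, and then by monotonicity to all real $m>0$. Inverting $Q$ gives (i).
\end{proof}

\section{The Dini threshold}

Call a nonnegative nondecreasing function $\omega$ on $[0,1]$ \emph{Dini} if $\int_0^1\omega(x)x^{-3/2}dx<\infty$. In that case $\omega(x)=o(\sqrt x)$. We first express $c_V$ through $U$.

\begin{lemma}\label{poisson}
Suppose that $0\in S$ and that $|U|\le\bar\omega$ on $[0,1]$ for a Dini function $\bar\omega$. Then $c_V$ exists, and as $z\to0$,
\[
c_V=\frac1{2\pi}\int_0^\infty\frac{U(x)}{x^{3/2}}\,dx,\qquad U(z)=2c_V\operatorname{Re}\sqrt{-z}+o(\sqrt{|z|}).
\]
\end{lemma}

\begin{proof}
Let $c_*$ denote the stated integral, including the factor $1/(2\pi)$. The function $s\mapsto U(s^2)$ is harmonic in the upper half-plane, continuous up to the boundary, and of logarithmic growth. Hence
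\[
U(s^2)=\frac{\operatorname{Im}s}\pi\int_\RR\frac{U(t^2)}{|s-t|^2}\,dt .
\]
Fix a large $T$ and let $s\to0$. The range $|t|\le T|s|$ contributes at most $\bar\omega(T^2|s|^2)=o(|s|)$. On the remaining range $|s-t|^2=t^2(1+O(1/T))$, so it contributes $(2c_*+O(1/T)+o(1))\operatorname{Im}s$. Letting $T\to\infty$ proves the expansion with $c_*$ in place of $c_V$. Lemma \ref{tauber}, applied to the measures $r^{-1/2}\mu(r\,\cdot)$ as $r\downarrow0$, gives $M(r)/\sqrt r\to2c_*/\pi$.
\end{proof}

We will also use the shape of $U$ off the support. It is concave on each bounded gap of $S$ and increasing to the right of $S$. Suppose $V\ge0$. If $\min S>0$, then $V(x)-\int\log|x-y|\,\mu(dy)$ would be strictly smaller at $0$ than at $\min S$, which is impossible. With \eqref{EL} we conclude that
\begin{equation}\label{pos}
V\ge0\quad\Longrightarrow\quad0\in S\ \text{ and }\ U\ge0\text{ on }[0,\infty).
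\end{equation}

\begin{proof}[Proof of Theorem \ref{dini}(a)]
If $0\notin S$, then $c_V=0$ and there is nothing more to prove. Otherwise put
\[
\bar\omega(x)=\sum_{i\ge0}\omega(2^{-i})\min(1,2^{i+1}x)+\min(1,x)\max_S|V| .
\]
This function is concave and nondecreasing, and it dominates $|V|$ on $[0,1]\cup S$. It is Dini because $\int_0^\infty\min(1,x/r)x^{-3/2}dx=4r^{-1/2}$. The function $U+\bar\omega$ is nonnegative on $S$, concave on the bounded gaps, and increasing beyond $S$, so it is nonnegative on $[0,\infty)$. Also $U\le V\le\bar\omega$ on $[0,1]$. Thus Lemma \ref{poisson} applies. If $V\ge0$, it gives $c_V>0$ by \eqref{pos}, since $U(x)\to\infty$ at infinity.

Suppose $c_V>0$. We show that $\nu(dy)=c_V\,dy/(\pi\sqrt y)$ is a profile, with $\delta_0=1$. Here $u(z)=2c_V\operatorname{Re}\sqrt{-z}$ vanishes on $[0,\infty)$, and (P1) is clear. For (P2) take
\[
\eps_i=\frac{2\omega(2r_i)}{\sqrt{r_i}}+\frac\eps2\one_{\{i=0\}} .
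\]
The Dini condition gives $\sum\eps_i\le\eps$ for small $\delta$. For $x\in[r_i,2r_i]$, \eqref{g} gives $\Omega(x)\ge2\omega(2r_i)\log2\ge|V(x)|$. On the annulus in (P2), $\Omega\ge\frac\eps2\sqrt\delta\log\frac32$, whereas $|U-u|=o(\sqrt\delta)$ by Lemma \ref{poisson}. So (P2) holds for small $\delta$. Since $V(x)=o(\sqrt x)$, Proposition \ref{conv} applies with $\ell_n=(c_Vn)^{-2}$.
\end{proof}

For (b) we add bumps to the potential that raise the edge constant. We then cut narrow slits in them, which a gas of given finite size ignores but the equilibrium measure does not. Start from
\[
V_0(x)=4\sqrt{(x-1)_+}\,.
\]

\begin{lemma}\label{bump}
Suppose $\omega$ is not Dini. For every $r\in(0,1]$ and every $B$ there is a continuous $\psi$, compactly supported in $(0,r)$ and with $0\le\psi\le\omega$, such that $c_W\ge B$ for every potential $W\ge V_0+\psi$ that vanishes near $0$.
\end{lemma}

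\begin{proof}
The map $z=(2-\zeta-\zeta^{-1})/4$ takes $\{|\zeta|>1\}$ onto $\CC\setminus[0,1]$, and takes $e^{i\vartheta}$ to $x=\sin^2(\vartheta/2)$. Fix a smooth nonzero function $\chi:\RR\to[0,1]$ supported in $(1,2)$, and a small $b_*\in(0,1)$. For $i\ge1$ put
\[
\psi_i(\vartheta)=b_i2^{-i}\chi(2^i|\vartheta|),\qquad b_i=\min\bigl\{b_*,\ 2^i\omega(\sin^2 2^{-i-1})\bigr\}.
\]
These functions have disjoint supports, and $\psi_i\le\omega$ as a function of $x$. Since $\omega$ is not Dini, $\sum b_i=\infty$. Let $\psi=\sum_{i=p}^q\psi_i$, with $p$ so large that its support in $x$ lies in $(0,r)$. Let $h$ be the bounded harmonic extension of $\psi$ to $|\zeta|>1$.

The contribution of $\psi_i$ to the radial derivative of $h$ at $e^{i\vartheta}$ is
\[
\frac1{2\pi}\int_{-\pi}^\pi\frac{\psi_i(\vartheta+t)+\psi_i(\vartheta-t)-2\psi_i(\vartheta)}{4\sin^2(t/2)}\,dt .
\]
This is nonnegative where $\psi_i$ vanishes, and is at least $-Cb_i$ everywhere. So for small $b_*$ the function $v=\log|\zeta|+h$ has nonnegative radial derivative on the unit circle. As a function of $z$, it is therefore continuous and subharmonic on $\CC$, with $v=\log|z|+O(1)$ at infinity.

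On $[0,1]$ we have $v=\psi$. A point $x>1$ corresponds to $\zeta=-s$ with $\log s\le2\sqrt{x-1}$. Since $\psi\le1$ is supported in $|\vartheta|\le1$, Poisson's formula gives $h\le(s^2-1)/(s^2+1)\le\log s$ there. Hence $v\le V_0+\psi\le W$ on $[0,\infty)$.

Let $U_W$ be the function $U$ associated with $W$. The difference $v-U_W$ is subharmonic off the equilibrium support, bounded at infinity, and nonpositive on that support by \eqref{EL}. So $U_W\ge v$ everywhere. Because $W$ vanishes near $0$, the proof of part (a) shows that Lemma \ref{poisson} applies. With \eqref{pos} it yields
\[
c_W\ge\frac1{2\pi}\int_0^1\psi\,x^{-3/2}\,dx\ge c\sum_{i=p}^qb_i ,
\]
and it remains to take $q$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dini}(b)]
We construct potentials $V_k\ge V_0$ vanishing on $[0,r_k]$, starting with $r_0=1$. Given $V_{k-1}$, use Lemma \ref{bump} to choose $\psi$, supported in a compact interval $I_k\subset(0,r_{k-1})$, such that $W=V_{k-1}+\psi$ satisfies $\PP(\Lambda_1\ge c_W^2/k)<1/k$. Part (a) applies to $W$. So there is $n_k\ge k$ such that, in the ensemble of size $n_k$ with potential $W$,
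\begin{equation}\label{small}
\PP(n_k^2\lambda_1\ge1/k)<1/k .
\end{equation}

Let $T_d$ be the Chebyshev polynomial of degree $d$, transferred affinely from $[-1,1]$ to $I_k$. Put
\[
V_k=V_{k-1}+\psi\,\min\bigl\{1,\,(d\,|T_d|-1)_+\bigr\},\qquad E_k=\{x\in I_k:|T_d(x)|\le1/d\}.
\]
Then $V_k=0$ on $E_k$. Also $V_{k-1}\le V_k\le W$, and $V_k=W$ outside a set of Lebesgue measure $O(1/d)$. By dominated convergence, with $n_k$ fixed, \eqref{small} holds for $V_k$ when $d$ is large. We also take $d$ so large that $d^{-1}\log(2d)\le\min I_k$. Finally choose $0<r_k<\min(1/k,\min I_k)$ with $\beta n_k^2\omega(r_k)\le1$.

The intervals $I_k$ are disjoint and accumulate only at $0$. So $V=\lim V_k$ is a nonnegative potential with $V\le\omega$ on $[0,1]$. Moreover $0\le V-V_k\le\omega(r_k)$. At size $n_k$, the density \eqref{law} for $V$ is thus at most $e$ times that for $V_k$. By \eqref{small}, $n_k^2\lambda_1\to0$ in probability.

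It remains to show that $c_V$ exists and lies in $(0,\infty)$. By \eqref{pos} and \eqref{EL}, $0\le U\le V$ on $[0,\infty)$. Hence $U=0$ on each $E_k$ and on $[0,1]\setminus\bigcup_kI_k$. The set $E_k$ is the full preimage of $[-1,1]$ under the polynomial $F=dT_d$. Its Green function with pole at infinity is therefore $d^{-1}\log|F+\sqrt{F^2-1}|$, which is at most $d^{-1}\log(2d)$ on $I_k$. By the maximum principle, $U$ lies below this Green function. Thus $0\le U(x)\le x$ on all of $[0,1]$, and Lemma \ref{poisson} gives $0<c_V<\infty$.
\end{proof}

\end{document}
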